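\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{Fibered 2-knots are classified by their monodromies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two smoothly fibered 2-knots are topologically equivalent if and only if their monodromies are conjugate rel boundary. In particular, such a knot is equivalent to its Gluck partner exactly when the boundary Dehn twist of the fiber is a commutator with the monodromy. We use this to classify the twist spins and branched twist spins of all classical knots. For $m\geq2$, the $m$-twist spin of a nontrivial oriented knot determines both $m$ and the knot, it is determined by its exterior only when $m=2$, and it is reversible only when the knot is $(+)$-amphicheiral. We also decide which 2-knots with spherical closed fiber are determined by their exteriors. These results complete work of Gordon, Hillman--Plotnick, Litherland, and Plotnick--Suciu.
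\end{abstract}

\maketitle

\section{Background and main results}\label{sec:intro}

Let $F$ be a closed connected oriented 3-manifold with a chosen ball $B$, let $F^\circ$ be the complement of the interior of $B$, and let $\M(F)$ be the smooth mapping class group of $F^\circ$ rel boundary. The generator of $\pi_1(SO(3))$, applied in a collar, defines the \emph{boundary Dehn twist} $\delta\in\M(F)$, a central element with $\delta^2=1$. For $\phi\in\M(F)$, we denote by $\K(F,\phi)$ the binding of the open book with page $F^\circ$ and monodromy $\phi$. This is an oriented 2-sphere in an oriented 4-manifold. When that manifold is a homotopy sphere, we call $\phi$ \emph{admissible} and $\K(F,\phi)$ a \emph{fibered 2-knot} with \emph{closed fiber} $F$. Two 2-knots are \emph{equivalent} if they are related by a homeomorphism of pairs preserving both orientations. Up to orientations, the only 2-knot which can share its exterior with $\K(F,\phi)$ is its \emph{Gluck partner} $\K(F,\phi\delta)$ \cite{Gluck}. A 2-knot is \emph{reflexive}, or determined by its exterior, if it is equivalent to its Gluck partner after some change of orientations.

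Fibered classical knots are classified by their monodromies. For 2-knots, the difficulty is that twists along 2-spheres in the fiber, $\delta$ among them, act trivially on the fundamental group. Even the comparison of $\phi$ with $\phi\delta$ has been carried out one class of examples at a time, beginning with the method of Cappell and Shaneson \cite{CS} and the examples of Gordon \cite{Gordon76}; see \cite[Part III]{Hillman} for an account. Our starting point is a recent construction of Lindblad \cite{Lindblad}, which has a local precursor in \cite[Subsection 4.1]{BK}. A symmetry $a$ which rotates a ball can be untwisted along a path of rotations to give a mapping class $a^\circ$ rel boundary. Relations between symmetries then hold up to powers of $\delta$, which are computed in the spin group. In particular, commuting half-turns $a,c$ about perpendicular axes satisfy $[a^\circ,c^\circ]=\delta$, where $[x,y]=xyx^{-1}y^{-1}$. Lindblad uses this to study abelianized mapping class groups, but it also says that $a^\circ$ and $a^\circ\delta$ define the same open book. For instance, let $a$ be the deck transformation of the double branched cover of a strongly invertible knot and let $c$ be a lift of the inversion. Then $\K(F,a^\circ)$ is the 2-twist spin of the knot, and the commutator identifies it with its Gluck partner, orientations included. We show that all coincidences between fibered 2-knots have an explanation of this kind.

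\begin{theorem}[Main Theorem]\label{thm:main}
For fibered 2-knots $\K(F,\phi)$ and $\K(F',\phi')$, the following are equivalent:
\begin{enumerate}
\item the knots are equivalent by a homeomorphism;
\item the knots are equivalent by a diffeomorphism;
\item some orientation-preserving diffeomorphism $F\to F'$ identifying the chosen balls conjugates $\phi$ to $\phi'$.
\end{enumerate}
In particular, $\K(F,\phi)$ is equivalent to its Gluck partner if and only if $\delta=[\phi^{-1},\psi]$ for some $\psi\in\M(F)$.
\end{theorem}

No assumption is made on the fiber or the monodromy. For a single aspherical fiber, the theorem is close to the arguments of \cite{CS,Gordon76,HP}, and spherical fibers were studied in \cite{PS}. To our knowledge the general statement is new.

Our principal application is to the twist spins of Zeeman \cite{Zeeman}. For an oriented knot $K\subset S^3$, an integer $m\geq2$, and an integer $j$ coprime to $m$, there is a \emph{branched twist spin} $K^{m,j}\subset S^4$, whose definition we recall in Subsection \ref{sub:def}. The ordinary $m$-twist spin is $K^{m,1}$. We write $rK$ for $K$ with its string orientation reversed, and $\overline K$ for $K$ with the ambient orientation reversed.

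\begin{theorem}\label{thm:spins}
Let $K,K'$ be nontrivial oriented knots. The 2-knots $K^{m,j}$ and $(K')^{m',j'}$ are equivalent if and only if $m=m'$ and either
\[K'=K\ \text{ and }\ j'\equiv j\pmod{2m},\qquad\text{or}\qquad K'=rK\ \text{ and }\ j'\equiv-j\pmod{2m}.\]
\end{theorem}

\begin{corollary}\label{cor:spins}
Let $K$ be a nontrivial oriented knot and let $m\geq2$.
\begin{enumerate}
\item The $m$-twist spin of $K$ determines $m$ and $K$.
\item $K^{m,j}$ is reflexive if and only if $m=2$.
\item $K^{m,j}$ is equivalent to its reverse if and only if $K=\overline K$, and to its mirror image if and only if $K=rK$.
\end{enumerate}
\end{corollary}

Hillman \cite{Hillman23} showed that only finitely many branched twist spins share a given group, and Theorem \ref{thm:spins} gives the complete classification. Regarding (2), Gordon \cite{Gordon76} showed that 2-twist spins are reflexive and found non-reflexive odd twist spins. Plotnick \cite{Plotnick86} treated all monodromies of odd order (see also \cite{Fukuda}), and Hillman and Plotnick \cite{HP} treated all $m>2$ for simple knots $K$. This left satellite and composite knots with $m$ even. Regarding (3), Litherland \cite{Litherland} showed that symmetries of $K$ give the stated symmetries of its twist spins, and Gordon \cite{Gordon03} proved the converse for reversibility in many cases. The general converse cannot be read off from the exterior. For example, $K=8_{17}$ satisfies $\overline K=rK\neq K$, so the reverse of its 2-twist spin is its Gluck partner, and only $\delta$ tells the two apart.

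Plotnick and Suciu \cite{PS} sorted the fibered 2-knots with spherical closed fiber into seventeen families and decided reflexivity for ten of them. Jab{\l}onowski \cite{Jab} has recently treated further examples. Lens space fibers always give reflexive knots, because there $\delta=1$. The remaining fibers admit a uniform answer.

\begin{theorem}\label{thm:spherical}
Suppose $\pi_1(F)$ is finite and not cyclic. A fibered 2-knot $\K(F,\phi)$ is reflexive if and only if $\phi^2$ acts trivially on $\pi_1(F)$.
\end{theorem}

Each remaining section is built around one proposition. Section \ref{sec:fiber} shows that an equivalence of knots determines the fiber, and determines the monodromy up to sphere twists. This step is a form of results of Turaev \cite{Turaev} and Kwasik--Schultz \cite{KS}. Section \ref{sec:twists} contains the main new step: a product of sphere twists is a commutator of the monodromy with another such product exactly when it leaves a certain spin bordism class unchanged. Theorem \ref{thm:main} follows. Sections \ref{sec:spins} and \ref{sec:spherical} solve the resulting conjugacy problems by untwisting symmetries in the manner of \cite{Lindblad}. We use geometrization of 3-manifolds throughout.

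The proof uses that the ambient manifold is a homology sphere. This excludes from the fiber the prism manifolds whose boundary twists are nontrivial but homotopic to the identity \cite{Hendriks,FW}, and we leave the following question open.

\begin{question}
For such a prism manifold $F$, are $\K(F,1)$ and $\K(F,\delta)$ equivalent by a diffeomorphism?
\end{question}

\section{Recovering the fiber}\label{sec:fiber}

The purpose of this section is Proposition \ref{pro:fiber}. We write $\pi=\pi_1(F)$, based in $B$, and let $M_\phi$ be the mapping torus of $\phi$ extended by the identity over $B$. It contains the \emph{tube} $B\times S^1$, and $\pi_1(M_\phi)=\pi\rtimes_\phi\Z$, with the core of the tube generating $\Z$. The open book has fundamental group $\pi/\langle\langle x^{-1}\phi_*(x)\rangle\rangle$. So if $\phi$ is admissible, then $\phi_*-1$ is an automorphism of $H_1(F)$ and $M_\phi$ has the homology of $S^1\times S^3$.

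\begin{proposition}\label{pro:fiber}
An equivalence of fibered 2-knots $\K(F,\phi)\to\K(F',\phi')$ gives an orientation-preserving homeomorphism $g:M_\phi\to M_{\phi'}$ which is the identity on the tube. The restriction $\theta:\pi\to\pi'$ of $g_*$ satisfies $\theta\phi_*=\phi'_*\theta$, and it is induced by an orientation-preserving diffeomorphism $F\to F'$ identifying the chosen balls.
\end{proposition}

We realize $\theta$ on each irreducible summand in Subsection \ref{sub:irred} and assemble the pieces in Subsection \ref{sub:assemble}.

\subsection{Irreducible summands}\label{sub:irred}

Fix a prime decomposition
\begin{equation}\label{eq:prime}
F=F_1\,\#\cdots\#\,F_k\,\#\,\ell(S^1\times S^2),\qquad \pi=G_1*\cdots*G_k*\Z^{*\ell},
\end{equation}
with each $F_i$ irreducible, and let $p_i:\pi\to G_i$ be the projection. Each $F_i$ is either aspherical or a spherical space form $S^3/G_i$. We use primes for the corresponding data of $F'$. Given an isomorphism $\theta:\pi\to\pi'$, the Kurosh theorem gives $k=k'$, $\ell=\ell'$, and a numbering for which $\theta(G_i)$ is conjugate to $G_i'$. Then $\theta_i:=p_i'\theta|_{G_i}$ is an isomorphism onto $G_i'$, and $p_i'\theta$ kills $G_n$ for $n\neq i$.

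\begin{lemma}\label{lem:summands}
Suppose $\theta$ is induced by an oriented topological $h$-cobordism from $F$ to $F'$. Then each $\theta_i$ is induced by an orientation-preserving diffeomorphism $F_i\to F_i'$. If $G_i$ is finite, there is a $\theta_i$-equivariant orientation-preserving isometry of $S^3$.
\end{lemma}

\begin{proof}
The isomorphism $\theta$ takes $[F]\in H_3(\pi)=\bigoplus H_3(G_i)$ to $[F']$, so $\theta_i$ takes $[F_i]$ to $[F_i']$. Every isomorphism between fundamental groups of closed aspherical 3-manifolds is induced by a diffeomorphism \cite[Section 2.1]{AFW}, which settles the case of infinite $G_i$.

Suppose $G_i$ is finite. A closed oriented 3-manifold with a homomorphism from its fundamental group to $G_i'$ has an Atiyah--Singer invariant $\rho:G_i'\setminus\{1\}\to\mathbb C$. This invariant is preserved by topological $h$-cobordisms \cite[Chapter 14B]{Wall} and is additive under connected sum. It vanishes for trivial homomorphisms and for $S^1\times S^2$. Applying it to $(F,p_i'\theta)$ and $(F',p_i')$, we find that the two free orthogonal actions on $S^3$, compared through $\theta_i$, have equal invariants. Free orthogonal actions on a sphere with equal invariants are orthogonally equivalent \cite[Theorem 7.27 and its proof]{AB}, so there is a $\theta_i$-equivariant isometry. Its degree is congruent to $1$ modulo $|G_i|$, because $[F_i]$ generates $H_3(G_i)\cong\Z/|G_i|$. It therefore preserves orientation unless $|G_i|=2$, in which case we may compose it with a reflection.
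\end{proof}

\subsection{Assembling the summands}\label{sub:assemble}

\begin{proof}[Proof of Proposition \ref{pro:fiber}]
By uniqueness of normal bundles \cite[Section 9.3]{FQ}, we may isotope the equivalence to be a bundle isomorphism near the knot. It preserves the orientations of the base and the fiber, and $[S^2,SO(2)]$ is trivial, so we may take it to be the identity of $S^2\times D^2$. Replacing $S^2\times D^2$ by the tube gives $g$. The map $g_*$ preserves the commutator subgroup, which is $\pi$, as well as the core of the tube. Hence $\theta\phi_*=\phi'_*\theta$.

Lift $g$ to $\widetilde g:F\times\mathbb R\to F'\times\mathbb R$. For large $t$, the region between $\widetilde g(F\times\{0\})$ and $F'\times\{t\}$ is an $h$-cobordism inducing $\theta$. The connected sum of the diffeomorphisms of Lemma \ref{lem:summands} is then a diffeomorphism $h:F\to F'$ for which $h_*^{-1}\theta$ restricts to a conjugation on each $G_i$. By the Fouxe-Rabinovitch generators for the automorphism group of a free product, such an automorphism is a product of conjugations of single factors and of transvections, permutations, and inversions of free generators. These are induced by slides of summands and by slides, interchanges, and flips of handles, all of which lie in $\M(F)$ \cite[Section 2]{HW}.
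\end{proof}

\section{Sphere twists as commutators}\label{sec:twists}

Let $T$ be the kernel of $\M(F)\to\operatorname{Aut}(\pi)$. Proposition \ref{pro:fiber} reduces Theorem \ref{thm:main} to a comparison of $\phi$ with $\phi\kappa$ for $\kappa\in T$, which we now carry out.

Let $\Omega_*$ denote topological spin bordism. For admissible $\phi$, the manifold $M_\phi$ has two spin structures, and exactly one of them restricts on the tube $B\times S^1$ to the product with the bounding spin structure of $S^1$. With this structure, $M_\phi$ defines a class
\[b(\phi)\in\Omega_4(B\Pi),\qquad\Pi:=\pi\rtimes_\phi\Z.\]
The homeomorphisms $g$ of Proposition \ref{pro:fiber} preserve this class. Note that $\phi\kappa$ is admissible and has the same group $\Pi$.

\begin{proposition}\label{pro:twists}
Let $\phi$ be admissible and let $\kappa\in T$. Then $b(\phi\kappa)=b(\phi)$ if and only if $\kappa=[\phi^{-1},\lambda]$ for some $\lambda\in T$. Moreover, if $F$ is irreducible, then $T$ is generated by $\delta$, and $\delta\neq1$ unless $\pi$ is finite of odd order.
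\end{proposition}

We describe $T$ in Subsection \ref{sub:T} and compute its effect on $b$ in Subsection \ref{sub:bordism}. Subsection \ref{sub:proof} proves the proposition and Theorem \ref{thm:main}, and Subsection \ref{sub:sums} records a consequence for connected sums.

\subsection{The twist subgroup}\label{sub:T}

In the decomposition \eqref{eq:prime}, let $\delta_i$ be the twist along the sphere bounding $F_i^\circ$, and let $\sigma_1,\dots,\sigma_\ell$ be the twists along one nonseparating sphere in each $S^1\times S^2$. The group $T$ is generated by the $\delta_i$ and the $\sigma_n$ (see \cite{McC} and \cite[Proposition 2.1 and Appendix]{HW}). It is thus an elementary abelian 2-group.

Each $\kappa\in T$ acts on the spin structures of $F$ as translation by a class $s(\kappa)\in H^1(F;\Z/2)$. For a twist along a sphere, this class is dual to the sphere. The classes $s(\sigma_n)$ are linearly independent and $s(\delta_i)=0$, so $T_0:=\ker s$ is generated by the $\delta_i$.

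Let $I$ be the set of $i$ for which $G_i$ is infinite or of even order. For $i\notin I$, the summand $F_i$ is a lens space. It has an effective circle action with a fixed circle, so $\delta_i=1$. Hence $T_0$ is generated by the $\delta_i$ with $i\in I$. We also note that the classes $[F_i]$ with $i\in I$ form a basis of $H_3(\pi;\Z/2)$.

\subsection{The bordism class of a twist}\label{sub:bordism}

Fix an admissible $\phi$, and give $F$ the spin structure restricted from $M_\phi$. For $\kappa\in T_0$, this structure extends uniquely to a spin structure on $M_\kappa$ which is bounding on the tube. The projection $\pi_1(M_\kappa)=\pi\times\Z\to\pi$ then gives a class $\beta(\kappa)\in\Omega_4(B\pi)$. Let $\iota:\pi\to\Pi$ be the inclusion and let $\eta\in\Omega_1\cong\Z/2$ be the nonbounding circle.

\begin{lemma}\label{lem:additive}
The map $\beta$ is a homomorphism, and
\[\beta(\phi\kappa\phi^{-1})=\phi_*\beta(\kappa),\qquad b(\phi\kappa)=b(\phi)+\iota_*\beta(\kappa),\qquad\beta(\delta_i)=\eta\cdot[F_i].\]
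\end{lemma}

\begin{proof}
Two mapping classes which preserve the spin structure have unique lifts to the spin frame bundle equal to the identity over $B$. These lifts, together with the spin structure of a planar pair of pants $P$, give a spin structure on the $F$-bundle over $P$ with those two monodromies. It is bounding on the tubes of all three boundary components. This bordism shows that $\beta$ is a homomorphism and proves the second formula. The first formula holds because $\phi$ preserves the spin structure of $F$.

Write $F=F_i\,\#\,N$ with $B\subset N$. The manifold $M_{\delta_i}$ consists of $F_i^\circ\times S^1$ and $N^\circ\times S^1$, glued along $S^2\times S^1$ by the nontrivial loop of rotations. This gluing map extends over $D^3\times S^1$ and exchanges its two spin structures. Attaching $D^3\times S^1\times[0,1]$ along a collar of the gluing hypersurface therefore gives a spin bordism from $M_{\delta_i}$ to $(F_i\times S^1)\sqcup(N\times S^1)$, where the first circle is nonbounding and the second is bounding. The map to $B\pi$ extends over this bordism and kills both circle factors. The third formula follows.
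\end{proof}

We detect $\eta\cdot[F_i]$ in the term $E_{3,1}$ of the Atiyah--Hirzebruch spectral sequence, as in Teichner's stable classification of 4-manifolds \cite{Teichner}. The class $\eta\cdot[F_i]$ has filtration at most $3$ and is represented there by $[F_i]\in H_3(-;\Z/2)$. The only differential with that target is
\[d_2:H_5(-;\Z)\to H_3(-;\Z/2).\]
For a general 3-manifold group this differential can be nonzero. Admissibility forces it to vanish.

\begin{lemma}\label{lem:d2}
This differential is zero for both $B\pi$ and $B\Pi$.
\end{lemma}

\begin{proof}
The group $H_5(\pi)$ is the sum of the $H_5(G_i)$ with $G_i$ finite, so for $\pi$ it suffices to treat one such $G_i$. The automorphism $\phi_*$ permutes the conjugacy classes of the factors $G_n$. Let $\psi$ be the first return automorphism of $G_i$, which is defined up to conjugation. The sum of the $H_1(G_n)$ over the orbit of $i$ is a finite invariant subgroup of $H_1(F)$. On it $\phi_*-1$ is injective, and hence surjective. It follows that the coinvariants $H_1(G_i)_\psi$ vanish.

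Since $\phi$ preserves orientation, $\psi$ fixes $[F_i]$, so it acts trivially on $H_3(G_i)$ and on $H^4(G_i)\cong\Z/|G_i|$. The group $G_i$ acts freely on $S^3$, so cap product with a generator of $H^4(G_i)$ is an isomorphism $H_5(G_i)\to H_1(G_i)$. This isomorphism commutes with $\psi$, and thus $H_5(G_i)_\psi=0$. The differential commutes with $\psi$ and its target $H_3(G_i;\Z/2)$ has order at most two, so it factors through these coinvariants and is zero.

Finally, $H_4(\pi)=0$, so the Wang sequence shows that $H_5(\pi)\to H_5(\Pi)$ is onto. The claim for $\Pi$ follows by naturality.
\end{proof}

By Lemmas \ref{lem:additive} and \ref{lem:d2}, taking the image of $\beta(\kappa)$ in $E^\infty_{3,1}$ defines a homomorphism
\begin{equation}\label{eq:e}
e:T_0\to H_3(\pi;\Z/2),\qquad e(\delta_i)=[F_i].
\end{equation}
It takes a generating set of the elementary abelian 2-group $T_0$ to a basis, so it is an isomorphism. It carries conjugation by $\phi$ to $\phi_*$.

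\subsection{Conjugating the monodromy}\label{sub:proof}

\begin{proof}[Proof of Proposition \ref{pro:twists}]
The last sentence follows from Subsection \ref{sub:T} and \eqref{eq:e}. Since $T$ is abelian and normal, $C(\lambda):=[\phi^{-1},\lambda]$ is an endomorphism of $T$, and
\[\lambda(\phi\kappa)\lambda^{-1}=\phi\,C(\lambda)\kappa.\]
Conjugation by $\lambda$ gives a diffeomorphism of mapping tori which is the identity on the tube and on $\Pi$. So $b(\phi\kappa)$ depends only on $\kappa$ modulo $C(T)$, which proves one implication.

Conversely, suppose $b(\phi\kappa)=b(\phi)$. The map $\phi^*-1$ is bijective on $H^1(F;\Z/2)$, and hence on its invariant subgroup $s(T)$. After changing $\kappa$ by an element of $C(T)$, we may therefore assume $\kappa\in T_0$. Lemma \ref{lem:additive} now gives $\iota_*\beta(\kappa)=0$, and Lemma \ref{lem:d2} gives $\iota_*e(\kappa)=0$ in $H_3(\Pi;\Z/2)$. By the Wang sequence, $e(\kappa)$ lies in the image of $\phi_*-1$, which is also the image of $\phi_*^{-1}-1$. As $e$ is an equivariant isomorphism, $\kappa\in C(T_0)$.
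\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is clear that (3) implies (2) and that (2) implies (1). Assume (1), and use the diffeomorphism of Proposition \ref{pro:fiber} to identify $F'$ with $F$. Then $\phi'=\phi\kappa$ for some $\kappa\in T$, and $g$ induces the identity of $\Pi$. Hence $b(\phi\kappa)=b(\phi)$, and Proposition \ref{pro:twists} gives $\phi'=\lambda\phi\lambda^{-1}$. The final assertion is the case $\phi'=\phi\delta$.
\end{proof}

\subsection{Connected sums}\label{sub:sums}

A connected sum of fibered 2-knots $\K(F_i,\phi_i)$ has closed fiber $\#F_i$, and its monodromy is $\phi_i$ on $F_i^\circ$ and the identity elsewhere.

\begin{lemma}\label{lem:sums}
Suppose two connected sums of nontrivial fibered 2-knots with irreducible closed fibers are equivalent. Then their summands are equivalent in pairs.
\end{lemma}

\begin{proof}
Take $\theta$ as in Proposition \ref{pro:fiber}. Here $\ell=0$, so $p_i'\theta=\theta_ip_i$, and $\theta_i$ intertwines $\phi_i$ with $\phi_i'$. Cutting $M_\phi$ along the hypersurfaces $S^2\times S^1$, as in Lemma \ref{lem:additive}, gives a spin bordism to $\bigsqcup M_{\phi_n}$. Under the projection $\Pi\to G_i\rtimes\Z$, each $M_{\phi_n}$ with $n\neq i$ maps through a circle. It then bounds, since its signature and $\Omega_3$ vanish. So this projection takes $b(\phi)$ to $b(\phi_i)$, and therefore $\theta_i$ takes $b(\phi_i)$ to $b(\phi_i')$. Lemma \ref{lem:summands} realizes $\theta_i$ by a diffeomorphism, and Proposition \ref{pro:twists} shows that $\phi_i$ and $\phi_i'$ are conjugate.
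\end{proof}

\section{Twist spins}\label{sec:spins}

The main work of this section is the case of prime knots.

\begin{proposition}\label{pro:prime}
If $K,K'$ are prime and $K^{m,j}$ is equivalent to $(K')^{m',j'}$, then $m=m'$ and there is a sign $\epsilon$ such that $j'\equiv\epsilon j\pmod{2m}$, with $K'=K$ if $\epsilon=1$ and $K'=rK$ if $\epsilon=-1$.
\end{proposition}

We describe the monodromies in Subsection \ref{sub:def} and prove the proposition in Subsection \ref{sub:equivariant}, by replacing a conjugating mapping class with an actual symmetry. Theorem \ref{thm:spins} and Corollary \ref{cor:spins} follow in Subsection \ref{sub:composite}.

\subsection{Definition and symmetries}\label{sub:def}

Let $F$ be the $m$-fold cyclic branched cover of $K$, and let $a$ be the deck transformation which rotates by $2\pi/m$, in the right-handed sense, about the oriented branch circle. Center $B$ on this circle, in coordinates where $a$ is the rotation $R(2\pi/m)$ about a fixed axis. As in \cite[Subsection 4.2]{Lindblad}, define $a^\circ\in\M(F)$ by interpolating between the identity and $a$ across a collar through the rotations $R(2\pi t/m)$, $t\in[0,1]$. Then $(a^\circ)^m=\delta$. We set
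\[K^{m,j}:=\K(F,(a^\circ)^j).\]
For $j$ coprime to $m$, the ambient manifold is $S^4$, and $K^{m,1}$ is the $m$-twist spin of $K$, suitably oriented \cite{Zeeman,Pao,Plotnick84}. The knot $K^{m,j}$ depends only on $j$ modulo $2m$, and its Gluck partner is $K^{m,j+m}$.

Replacing $K$ by $rK$ inverts $a^\circ$, while replacing $K$ by $\overline K$ both inverts $a^\circ$ and reverses the orientation of $F$. The mirror image of $\K(F,\phi)$ is $\K(F,\phi^{-1})$, and its reverse is $\K(-F,\phi^{-1})$. Hence
\begin{equation}\label{eq:symmetries}
\overline{K^{m,j}}=K^{m,-j}=(rK)^{m,j},\qquad r(K^{m,j})=(\overline K)^{m,j}.
\end{equation}

\subsection{Equivariant diffeomorphisms}\label{sub:equivariant}

Let $K$ be prime. By the equivariant sphere theorem and the Smith conjecture \cite{Smith}, $F$ is irreducible and $\pi\neq1$. Let $\widetilde a$ be the lift of $a$ fixing the base point of the universal cover $\widetilde F$. The orbifold group $\Gamma=\pi\rtimes\langle\widetilde a\rangle$ acts on $\widetilde F$. We use the following consequences of the orbifold theorem \cite{BLP}, which divide the pairs $(K,m)$ into three types.

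\begin{enumerate}
\item[(A)] \emph{$\pi$ is infinite.} Every isomorphism $\Gamma\to\Gamma'$ between orbifold groups of this type is realized by an equivariant diffeomorphism $\widetilde F\to\widetilde F'$. For hyperbolic, Euclidean, and Seifert orbifolds this is the rigidity of Mostow, Bieberbach, and \cite{LR}, respectively. The remaining orbifolds are Haken, and \cite{Takeuchi} applies. See also \cite{BZ} for $m=2$.
\item[(B)] \emph{$\pi$ is finite and $m\geq3$.} Then $K$ is a trefoil and $m\leq5$, or $K$ is a $(2,\pm5)$ torus knot and $m=3$ \cite{Dunbar}. The group $\Gamma$ acts on $S^3$ by isometries, and $\pi$ is a quaternion, binary tetrahedral, or binary icosahedral group acting by multiplication on one side.
\item[(C)] \emph{$\pi$ is finite and $m=2$.} Then $K$ is a 2-bridge knot or a Montesinos knot of type $(2,3,3)$ or $(2,3,5)$ \cite{Dunbar}. These knots are distinguished from one another by their oriented double branched covers \cite[Chapter 12]{BuZ}. They have tunnel number one \cite{MSY}, so they satisfy $K=rK$.
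\end{enumerate}

In type (B), the centralizer of $\pi$ in $SO(4)$ consists of the multiplications on the other side, so it acts simply transitively on $S^3$.

\begin{lemma}\label{lem:order}
The automorphism $a_*$ of $\pi$ has order $m$.
\end{lemma}

\begin{proof}
Otherwise some power of $\widetilde a$ of prime order centralizes $\pi$. In type (A), Smith theory shows that its fixed set is a line. The group $\pi$ would act freely and properly on this line, which is impossible for the group of a closed aspherical 3-manifold. In type (B), no nontrivial element of the centralizer has a fixed point. In type (C), $a_*\neq1$ because $a^\circ$ is admissible and $\pi\neq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:prime}]
By Theorem \ref{thm:main}, there is a diffeomorphism $f:F\to F'$ conjugating $(a^\circ)^j$ to $(a'^\circ)^{j'}$. Lemma \ref{lem:order} gives $m=m'$, so the two pairs have the same type. In type (C), we conclude that $K'=K=rK$, and the odd numbers $j,j'$ automatically satisfy $j'\equiv\pm j\pmod4$.

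In types (A) and (B), we claim that there is an orientation-preserving based diffeomorphism $h:F\to F'$ with
\[h_*=f_*\qquad\text{and}\qquad ha^jh^{-1}=(a')^{j'}.\]
In type (A), extend $f_*$ to $\Gamma\to\Gamma'$ by $\widetilde a^j\mapsto(\widetilde a')^{j'}$ and realize this isomorphism equivariantly. The realization takes the fixed line of $\widetilde a$ to that of $\widetilde a'$, so an equivariant isotopy along the branch circle makes it based. It preserves orientation because it is homotopic to $f$. In type (B), Lemma \ref{lem:summands} provides an $f_*$-equivariant orientation-preserving isometry of $S^3$, which we make based by composing with an element of the centralizer. The conjugate of $\widetilde a^j$ by this isometry and $(\widetilde a')^{j'}$ both fix the base point and act in the same way on $\pi'$, so they are equal. This proves the claim.

Let $\epsilon=\pm1$ record whether $h$ preserves the orientation of the branch circle. Since $h$ descends to $S^3$, we have $K'=K$ or $K'=rK$ accordingly. Comparing rotation angles gives $hah^{-1}=(a')^\epsilon$, so $j'\equiv\epsilon j\pmod m$.

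After an equivariant isotopy, $h$ is given on the ball and its collar by some $A\in SO(3)$ with $AR(t)A^{-1}=R(\epsilon t)$. Thus $h$ conjugates $a^\circ$ to $(a'^\circ)^\epsilon$. The same is true of the diffeomorphism $h^\circ$ obtained by untwisting $A$ inside the ball, where $a^\circ$ is the identity. Now $f^{-1}h^\circ$ lies in $T$, which is generated by the central element $\delta$. So $f$ and $h^\circ$ define the same conjugation, and
\[(a'^\circ)^{\epsilon j}=(a'^\circ)^{j'}.\]
In types (A) and (B), Proposition \ref{pro:twists} gives $(a'^\circ)^m=\delta\neq1$. Therefore $j'\equiv\epsilon j\pmod{2m}$.
\end{proof}

\subsection{Composite knots}\label{sub:composite}

\begin{proof}[Proof of Theorem \ref{thm:spins}]
The conditions are sufficient by \eqref{eq:symmetries}. For necessity, write $K=K_1\,\#\cdots\#\,K_k$ with each $K_i$ prime. The page $F^\circ$ is the union of the $F_i^\circ$ with a ball having $k$ holes centered on an axis, on which $a$ is a rotation about that axis. Untwisting over this entire holed ball shows that $a^\circ=a_1^\circ\cdots a_k^\circ$. So $K^{m,j}$ is the connected sum of the $K_i^{m,j}$, and likewise for $K'$.

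By Lemma \ref{lem:sums} and Proposition \ref{pro:prime}, we have $m=m'$, and the prime summands of $K$ and $K'$ are matched with signs $\epsilon_i$ satisfying $j'\equiv\epsilon_ij\pmod{2m}$. Since $m$ does not divide $j$, we have $j\not\equiv-j\pmod{2m}$. All the signs are therefore equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spins}]
As $j\not\equiv-j\pmod{2m}$, Theorem \ref{thm:spins} shows that $K\mapsto K^{m,j}$ is injective on oriented knots. This gives (1), and with \eqref{eq:symmetries} it gives (3). By \eqref{eq:symmetries}, every reorientation of $K^{m,j}$ has the form $J^{m,j}$ for some knot $J$. Reflexivity thus forces $j+m\equiv\pm j\pmod{2m}$, so $m$ divides $2j$ and $m=2$. Conversely, for $m=2$ the Gluck partner $K^{2,j+2}=K^{2,-j}$ is the mirror image of $K^{2,j}$.
\end{proof}

\section{Spherical fibers}\label{sec:spherical}

For a spherical fiber, untwisting isometries produces every mapping class, and the quaternion computation behind Lindblad's commutator decides the whole conjugacy problem. Let $(q,w)\in\operatorname{Spin}(4)=S^3\times S^3$ act on $S^3$ by $x\mapsto qxw^{-1}$. Let $F=S^3/G$ with $G$ not cyclic, and let $\mathcal N\subset\operatorname{Spin}(4)$ be the preimage of the normalizer of $G$ in $SO(4)$. After possibly reversing orientation, we may assume that the preimage of $G$ has nonabelian projection to the first factor and projects into $S^1$ in the second \cite[Section 4]{Scott}.

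\begin{proposition}\label{pro:spherical}
If $F$ is the closed fiber of a fibered 2-knot, then $\M(F)\cong\pi_0(\mathcal N)$, with $\delta$ corresponding to $(-1,-1)$. The identity component of $\mathcal N$ is $\{1\}\times Z$, where $Z$ is $S^1$ or $S^3$.
\end{proposition}

We prove this in Subsection \ref{sub:untwist} and deduce Theorem \ref{thm:spherical} in Subsection \ref{sub:reflexive}.

\subsection{Untwisting isometries}\label{sub:untwist}

\begin{proof}[Proof of Proposition \ref{pro:spherical}]
Suppose $(q,w)$ centralizes $G$ in $SO(4)$. For each $(u,z)$ in the preimage of $G$, we then have $(quq^{-1},wzw^{-1})=\pm(u,z)$. The minus sign would make $u$ and $z$ purely imaginary, hence conjugate, and $(u,z)$ would be a nontrivial element of $G$ with a fixed point. So the sign is always positive. The preimage of the centralizer is therefore $\{\pm1\}\times Z$, where $Z$ is the centralizer of a subgroup of $S^1$ in $S^3$. As $G$ is finite, the identity component of $\mathcal N$ is $\{1\}\times Z$.

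The group $\operatorname{Spin}(4)$ is the universal cover of the oriented frame bundle of $F$. A path from $1$ to $\nu\in\mathcal N$ thus gives a path from the frame of $B$ to its image under the isometry $\nu$, uniquely up to homotopy. Dragging the ball back along this path defines a homomorphism $\pi_0(\mathcal N)\to\M(F)$. The image of $\nu$ acts on $G$ by conjugation, and the image of $(-1,-1)$ is $\delta$. This homomorphism is onto by Lemma \ref{lem:summands} and the fact that $\delta$ generates $T$. Its kernel lies in $\pi_0(\{\pm1\}\times Z)$, and is trivial because $\delta\neq1$ by Proposition \ref{pro:twists}.
\end{proof}

\subsection{Reflexivity}\label{sub:reflexive}

\begin{proof}[Proof of Theorem \ref{thm:spherical}]
An orientation-reversing isometry of $S^3$ exchanges the two factors of $\operatorname{Spin}(4)$, so it cannot normalize $G$. By Lemma \ref{lem:summands}, $F$ has no orientation-reversing diffeomorphism. Theorem \ref{thm:main} then shows that $\K(F,\phi)$ is reflexive exactly when $\phi\delta$ is conjugate to $\phi$ or $\phi^{-1}$ in $\M(F)$.

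Represent $\phi$ by $(q,w)\in\mathcal N$. By Proposition \ref{pro:spherical}, the first coordinate defines a homomorphism $\M(F)\to S^3$ taking $\delta$ to $-1$. If the knot is reflexive, then $-q$ is conjugate to $q^{\pm1}$, so $q$ is purely imaginary. The element $w$ normalizes $Z$, so the coset $wZ$ contains a purely imaginary quaternion, which we may take to be $w$. Then $(q,w)^2=(-1,-1)$. Thus $\phi^2=\delta$, which acts trivially on $G$.

Conversely, suppose $\phi^2$ acts trivially on $G$, so that $\phi^2\in\{1,\delta\}$. If $\phi^2=1$, then $q=\pm1$, and $\phi$ acts trivially on the nontrivial image of $G$ in $S^3/\{\pm1\}$ under the first projection. This image would be a quotient of the fundamental group of the open book, contradicting admissibility. Hence $\phi^2=\delta$, so $\phi\delta=\phi^{-1}$ and the knot is reflexive.
\end{proof}

\end{document}
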